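# The essential spectrum of Witten Laplacians with polynomial and o-minimal potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Johnsen asked which probability measures $e^{-\Phi}dx$ on $\mathbb R^n$ satisfy the Helffer–Sjöstrand covariance identity. We answer this completely for polynomial $\Phi$, and for o-minimal $\Phi$ with subexponential Hessian. Put $\kappa=\liminf_{|x|\to\infty}\Phi(x)/|x|$. The Witten Laplacians on functions and on 1-forms have essential spectrum exactly $[\kappa^2/4,\infty)$. The identity holds if and only if $\kappa>0$, and the resolvents are compact if and only if $\kappa=\infty$. The logarithmic Sobolev inequality holds if and only if $\Phi$ grows at least quadratically. We also prove the Helffer–Nier conjecture for all polynomials bounded below, and disprove it for general polynomials.

## 1. Introduction

### 1.1 Setting

Let $\Phi\in C^2(\mathbb R^n,\mathbb R)$, $d\mu=e^{-\Phi}dx$ and $r=|x|$. Let $H_k$ be the space of $k$-forms with coefficients in $L^2(\mu)$. Give the exterior derivative $d$ its maximal domain, and let $d^*$ be its adjoint. The Witten Laplacian $A_k$ is the self-adjoint operator in $H_k$ associated with the closed form
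$$q(u)=\|du\|^2+\|d^*u\|^2 .$$
Smooth compactly supported forms are a form core, by cutting off and mollifying [J, Lemma 4.1]. One has $A_0=-\Delta+\nabla\Phi\cdot\nabla$ and $A_1=A_0+\Phi''$. The operator $A_0$ is unitarily equivalent to $-\Delta+\frac14|\nabla\Phi|^2-\frac12\Delta\Phi$.

For a probability measure $\mu$, the Helffer–Sjöstrand identity is
$$\operatorname{cov}_\mu(f,g)=\langle A_1^{-1}df,dg\rangle\qquad\text{for all }f,g\in H^1(\mu).\tag{HS}$$
Here $A_1$ is inverted on the closure of the exact forms, and (HS) includes the assertion that $A_1^{-1}df$ exists.

### 1.2 Previous results

Johnsen [J, Theorems 1.3 and 1.4] proved that (HS) is equivalent to closedness of the range of $A_0$. That is in turn the Poincaré inequality $\operatorname{Var}_\mu f\le C\|\nabla f\|^2$.

His explicit criterion [J, Theorems 1.6 and 1.7] gives (HS) and compact resolvents for $A_0$ and $A_1$. It assumes that $\Phi$ is smooth, that $|\nabla\Phi|\to\infty$, that $|\partial^\beta\Phi|\le C_\beta(1+|\nabla\Phi|)$ for $|\beta|\ge1$, and that the derivatives of some order are bounded. If also $x\cdot\nabla\Phi\ge cr^{1+\omega}$ near infinity, with $c,\omega>0$, then $A_1$ is strictly positive. This covers polynomials with positive definite leading part.

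The strongest further explicit criteria known to me are the following.

* The Poincaré inequality holds if, near infinity, $x\cdot\nabla\Phi\ge cr$ or $\theta|\nabla\Phi|^2-\Delta\Phi\ge c$, where $c>0$ and $0<\theta<1$ [BBCG].
* Helffer and Nier [HN, Theorem 10.16] prove that $A_0$ has compact resolvent for a polynomial $\Phi$ if $\sum_{|\beta|\ge1}|\partial^\beta\Phi|\to\infty$ and no nonzero "limiting polynomial" at infinity has a local minimum. They also treat special families.
* Li [L1] proves compactness under conditions that include a bound for the positive eigenvalues of $\Phi''$ by a multiple of $1+\operatorname{tr}(\Phi'')_-+|\nabla\Phi|^2+\sum_{2\le|\beta|\le m}|\partial^\beta\Phi|^{(2-\delta)/|\beta|}$, with $\delta>0$.
* Dai and Yan [DY] treat forms of all degrees when $|\nabla\Phi|^2$ dominates $\Phi''$.
* Concentration implies Poincaré or logarithmic Sobolev inequalities under suitable lower bounds on $\Phi''$ [W, M].

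These conditions are sufficient but not necessary. I know of no earlier explicit characterisation of the polynomial potentials satisfying (HS).

### 1.3 New results

Call $\Phi\in C^2(\mathbb R^n,\mathbb R)$ **admissible** if

* **(A1)** $\Phi$ is definable, with parameters, in an o-minimal expansion of the real field;
* **(A2)** $\log(1+\|\Phi''(x)\|)=o(|x|)$ as $|x|\to\infty$.

Every polynomial and every $C^2$ semialgebraic function is admissible. So is every $C^2$ function with polynomially bounded Hessian that is built from semialgebraic functions, $\exp$, $\log$ and $\arctan$ [DM]. A reader interested only in polynomials may read "definable" as "semialgebraic". Put
$$\kappa=\liminf_{|x|\to\infty}\frac{\Phi(x)}{|x|}.$$
For admissible $\Phi$, the condition $\kappa\ge0$ is automatic if $\Phi$ is bounded below or $\mu$ is finite (see (2.2)).

**Theorem 1.** *Let $\Phi$ be admissible with $0\le\kappa\le\infty$. Then*
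$$\sigma_{\rm ess}(A_0)=\sigma_{\rm ess}(A_1)=[\kappa^2/4,\infty),\qquad \sigma_{\rm ess}(A_k)\subset[\kappa^2/4,\infty)\quad\text{for all }k.$$
*In particular, $A_0$ has compact resolvent if and only if $\Phi(x)/|x|\to\infty$, and then every $A_k$ has compact resolvent.*

**Theorem 2.** *Let $\Phi$ be admissible and $\mu$ a probability measure. The following are equivalent.*

1. *(HS) holds.*
2. *The Poincaré inequality holds.*
3. *$A_1\ge c$ for some $c>0$.*
4. *$A_k\ge c$ for some $c>0$ and all $1\le k\le n$.*
5. *$\int e^{cr}d\mu<\infty$ for some $c>0$.*
6. *$\kappa>0$.*

**Theorem 3.** *Let $\Phi$ be admissible and $\mu$ a probability measure.*

*(a) If $\kappa>0$, the following inequality of Brascamp–Lieb type holds on $H^1(\mu)$:*
$$\operatorname{Var}_\mu f\le C\int\frac{1+r^2}{1+\Phi^2}\,|\nabla f|^2d\mu .$$

*(b) The logarithmic Sobolev inequality $\operatorname{Ent}_\mu(f^2)\le C\|\nabla f\|^2$ holds if and only if $\liminf\Phi/r^2>0$.*

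For smooth $\Phi$, let $K$ be the closure in $L^2(\mathbb R^{2n},dx\,dv)$ of the Kramers–Fokker–Planck operator
$$v\cdot\nabla_x-\nabla\Phi\cdot\nabla_v-\Delta_v+\tfrac14|v|^2-\tfrac n2$$
on $C_c^\infty$. It is maximal accretive [HN, Proposition 5.5]. Helffer and Nier conjectured that $K$ has compact resolvent if and only if $A_0$ does, and proved "only if" [HN, Conjecture 1.2 and Theorem 1.1]. The converse was known under additional conditions on the derivatives of $\Phi$ [HN, L2, BS]. See [ABL] for a recent discussion.

**Theorem 4.** *(a) The Helffer–Nier conjecture holds for every smooth admissible $\Phi$ with $\kappa\ge0$.*

*(b) It is false for $\Phi=x_1^2x_2^2-x_1^4x_2^4$ on $\mathbb R^2$, and for $\Phi=x^2-\cos(x^3)$ on $\mathbb R$.*

That functional inequalities force decay of $\mu$ is classical, as are upper bounds of the type $\inf\sigma_{\rm ess}(A_0)\le\kappa^2/4$ [BGL, Br]. The main new point is the converse: growth of $\Phi$ alone suffices, and it gives the sharp constant.

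**Examples.** For $\Phi=x^2+(y-x^m)^2$, the essential spectrum of $A_0$ is empty for $m=1$, equals $[\frac14,\infty)$ for $m=2$, and equals $[0,\infty)$ for $m\ge3$.

If $Q$ is *any* polynomial bounded below, then $\Phi=r^2+Q$, once normalised, satisfies (HS) and the logarithmic Sobolev inequality. All the $A_k$, and $K$, have compact resolvent.

Take for instance $Q=P^2$ with $P=y(y-x^2)$. On the parabola $y=x^2$, the Hessian is positive definite with trace $\sim8y^3$, whereas $|\nabla\Phi|^2\sim4y^2$ and the derivatives of order at least three are $O(y^{5/2})$. The square of a linear form occurs there as a limiting polynomial. On the curve $P=2$, as $y\to+\infty$,
$$(x,y)\cdot\nabla\Phi=2x^2-2y^2+24\to-\infty .$$
So the criteria quoted above from [J], [BBCG], [HN] and [L1] all fail for this potential.

**Method.** We construct an almost radial vector field, with small derivative, along which $\Phi$ grows at rate at least about $\Phi/r$. At finitely many points, suitable vectors are supplied by the velocities of definable curves. The Fefferman–Shvartsman finiteness principle then produces the field.

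## 2. Preliminaries

We use the following standard facts [vdD, Chapters 1, 3, 6, 7]. Sets described by first-order formulas in definable data are definable, and so are derivatives of definable functions. Moreover:

* **(O1)** A definable subset of $\mathbb R$ that is unbounded above contains a half-line.
* **(O2)** A definable family of nonempty sets has a definable choice function.
* **(O3)** A definable real function $h(t)$ is $C^1$ and monotone for large $t$, so it has a limit in $[-\infty,\infty]$. Applying this to $h'$ and using l'Hôpital's rule gives $\lim h'(t)=\lim h(t)/t$.

**Finiteness principle** [FS, Theorem 1.1]. *There is a constant $C_n$ with the following property. Let $E$ be a metric space, let $\eta>0$, and let $F(x)\subset\mathbb R^n$ be nonempty, compact and convex for each $x\in E$. Suppose that on every subset of $E$ with at most $2^n$ points there is an $\eta$-Lipschitz map $w$ with $w(x)\in F(x)$. Then there is such a map on all of $E$ with Lipschitz constant at most $C_n\eta$.*

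For admissible $\Phi$, put
$$M(t)=1+\max_{|x|\le5t}\big(|\Phi|+|\nabla\Phi|+\|\Phi''\|\big).$$
This function is definable, and integrating (A2) gives $\log M(t)=o(t)$. For $|x|\ge1$, we have $\Phi\le\Phi(x)+1$ on the ball of radius $1/M(|x|)$ about $x$. Hence
$$\mu(B(x,1))\ge e^{-\Phi(x)-o(|x|)}.\tag{2.1}$$
It follows that, for $c\ge0$ and $p\in\{1,2\}$,
$$\int e^{cr^p}d\mu<\infty\quad\Longrightarrow\quad\liminf\Phi/r^p\ge c.\tag{2.2}$$

## 3. The vector field

Write $s=\Phi/r$ and $Xf=X\cdot\nabla f$.

**Proposition 5.** *Let $\Phi$ be admissible with $\kappa\ge0$, and let $0<\varepsilon<1$. There are $R>0$ and a smooth real vector field $X$ on $\mathbb R^n$ such that, for $r\ge R$,*
$$|X-x/r|\le\varepsilon,\qquad\|DX\|\le\varepsilon,\tag{3.1}$$
$$X\Phi\ge(1-\varepsilon)s-\varepsilon,\tag{3.2}$$
$$X\Phi\le s+\varepsilon\quad\text{wherever }s\le1/\varepsilon.\tag{3.3}$$

*Proof.* It suffices to take $\varepsilon<1/2$ and prove the statement with $2\varepsilon$ in place of $\varepsilon$. For $x\ne0$, let $F_\varepsilon(x)$ be the set of $w\in\mathbb R^n$ such that
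$$|w-x/r|\le\varepsilon,\qquad w\cdot\nabla\Phi(x)\ge(1-\varepsilon)s(x)-\varepsilon,$$
and also $w\cdot\nabla\Phi(x)\le s(x)+\varepsilon$ if $s(x)\le1/\varepsilon$. This is a definable family of compact convex sets, possibly empty. Put
$$\Omega_t=\{t\le r\le4t\},\qquad\delta(t)=\frac1{tM(t)},\qquad\eta=\frac{\varepsilon}{C_n}.$$

**Step 1: one curve.** *If $\gamma$ is definable and $\gamma(t)\in\Omega_t$ for large $t$, then*
$$w_\gamma(t):=\frac{t\,\gamma'(t)}{|\gamma(t)|}\in F_\varepsilon(\gamma(t))\quad\text{for large }t.$$

By (O3), $\gamma(t)/t$ and $\gamma'(t)$ have a common limit $a$, with $1\le|a|\le4$. So $w_\gamma-\gamma/|\gamma|\to0$. With $h=\Phi\circ\gamma$,
$$w_\gamma\cdot\nabla\Phi(\gamma)=\frac t{|\gamma|}\,h',\qquad s(\gamma)=\frac t{|\gamma|}\,\frac ht .$$
By (O3) and $\kappa\ge0$, the functions $h'$ and $h/t$ have a common limit $b\in[0,\infty]$.

If $b<\infty$, both displayed quantities tend to $b/|a|\ge0$, so the required inequalities eventually hold. If $b=\infty$, then $h/t$ is eventually increasing, so $h'\ge h/t$. Thus $w_\gamma\cdot\nabla\Phi(\gamma)\ge s(\gamma)>1/\varepsilon$ for large $t$, which again proves the claim.

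**Step 2: finitely many points.** *For all large $t$, the following holds. If $m\le2^n$ and $x_1,\dots,x_m\in\Omega_t$ have mutual distances at least $\delta(t)$, there are $w_i\in F_\varepsilon(x_i)$ with $|w_i-w_j|\le\eta|x_i-x_j|$.*

Suppose not. Then for some fixed $m$ there are counterexamples $(t,x_1,\dots,x_m)$ with $t$ arbitrarily large. The set of counterexamples is definable. By (O1) and (O2), there are definable curves $\gamma_1,\dots,\gamma_m$ forming a counterexample for every large $t$. Put $w_i=w_{\gamma_i}$. By Step 1, $w_i\in F_\varepsilon(\gamma_i)$ for large $t$.

For $i\ne j$, write $z=\gamma_i-\gamma_j=\rho\omega$ with $\rho=|z|$. Since $\delta(t)\le\rho\le8t$, we have $\log\rho=o(t)$. The definable function $\rho'/\rho$ has a limit, and by l'Hôpital's rule that limit is $0$. Since $\omega$ is bounded and definable, (O3) gives $\omega'\to0$. Therefore $|z'|=o(|z|)$, and
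$$|w_i-w_j|\le\frac t{|\gamma_i|}|z'|+t|\gamma_j'|\left|\frac1{|\gamma_i|}-\frac1{|\gamma_j|}\right|\le|z'|+\frac{|\gamma_j'|}t|z|=o(|z|).$$
So the curves do not form a counterexample for large $t$, a contradiction.

**Step 3: one annulus.** Let $t$ be large, and let $E_t$ be a maximal $\delta(t)$-separated subset of $\Omega_t$. Step 2 with $m=1$ shows that $F_\varepsilon$ is nonempty on $E_t$. Step 2 and the finiteness principle give an $\varepsilon$-Lipschitz map $w$ on $E_t$ with $w(y)\in F_\varepsilon(y)$.

Extend $w$ to $\mathbb R^n$ by Kirszbraun's theorem, and mollify at scale $\delta(t)$. This gives a smooth field $X_t$ with $\|DX_t\|\le\varepsilon$.

Given $x\in\Omega_t$, choose $y\in E_t$ with $|x-y|\le\delta(t)$. Then $|X_t(x)-w(y)|\le2\varepsilon\delta(t)$. Since $\delta(t)M(t)=1/t$, the quantities
$$\frac x{|x|}-\frac y{|y|},\qquad s(x)-s(y),\qquad X_t(x)\cdot\nabla\Phi(x)-w(y)\cdot\nabla\Phi(y)$$
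are $O(1/t)$, uniformly in $x$. For large $t$ we have $s\ge-1/2$ on $\Omega_t$, so
$$X_t\Phi\ge(1-\varepsilon)s-\varepsilon-O(1/t)\ge(1-2\varepsilon)s-2\varepsilon .$$
Also, $s(x)\le1/(2\varepsilon)$ implies $s(y)\le1/\varepsilon$, and then $X_t\Phi(x)\le s(x)+2\varepsilon$. Thus $X_t(x)\in F_{2\varepsilon}(x)$ on $\Omega_t$.

**Step 4: gluing.** Take a smooth dyadic partition of unity with $\psi_j\ge0$, $\operatorname{supp}\psi_j\subset\Omega_{2^j}$ and $|\nabla\psi_j|\le C2^{-j}$. Put $X=\sum_{j\ge j_0}\psi_jX_{2^j}$, with $j_0$ large. For large $r$, convexity gives $X(x)\in F_{2\varepsilon}(x)$, and $\|DX\|\le\varepsilon+C/r\le2\varepsilon$. ∎

## 4. Proof of Theorem 1

### 4.1 The lower bound

The next lemma is a weighted form of the vector field method of Donnelly and Xavier [DX]. It holds for every $\Phi\in C^2$. We write $L_X$ for the Lie derivative and $\iota_X$ for the interior product, and identify vector fields with 1-forms.

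**Lemma 6.** *Let $X$ be a smooth real vector field, and put $G_X=X\Phi-3n\|DX\|$. For every smooth compactly supported $k$-form $u$,*
$$\int G_X|u|^2d\mu\le2\operatorname{Re}\langle L_Xu,u\rangle\le2\,\big\||X|u\big\|\,q(u)^{1/2}.\tag{4.1}$$
*If $|X|\le b$ and $G_X\ge c>0$ for $r\ge R$, then $\sigma_{\rm ess}(A_k)\subset[c^2/(4b^2),\infty)$.*

*Proof.* In Cartesian coordinates, $L_Xu=(X\cdot\nabla)u+Bu$, where $B$ is a matrix function with $\|B\|\le k\|DX\|$. Integration by parts gives
$$2\operatorname{Re}\langle(X\cdot\nabla)u,u\rangle=\int(X\Phi-\operatorname{div}X)|u|^2d\mu .\tag{4.2}$$
Since $|\operatorname{div}X|\le n\|DX\|$, the first inequality follows. By Cartan's formula,
$$\langle L_Xu,u\rangle=\langle\iota_Xu,d^*u\rangle+\langle du,X\wedge u\rangle .$$
The second inequality follows from Cauchy–Schwarz and the identity $|\iota_Xu|^2+|X\wedge u|^2=|X|^2|u|^2$.

For the last assertion, take a smooth $0\le\chi\le1$ that vanishes near $\{r\le R\}$ and equals $1$ near infinity. By (4.1) and density, every $u$ in the form domain satisfies
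$$\frac c{2b}\|\chi u\|\le q(\chi u)^{1/2}\le q(u)^{1/2}+\big\||\nabla\chi|u\big\| .$$
Let $u_j$ be a normalised, weakly null Weyl sequence for $\lambda\in\sigma_{\rm ess}(A_k)$. Then $q(u_j)\to\lambda$. Ellipticity of $d+d^*$ bounds $u_j$ in $H^1_{\rm loc}$, so $u_j\to0$ in $L^2_{\rm loc}$. Passing to the limit in the last display gives $c/(2b)\le\sqrt\lambda$. ∎

Let $0<c<\kappa$. Near infinity, the field of Proposition 5 satisfies
$$|X|\le1+\varepsilon,\qquad G_X\ge(1-\varepsilon)c-(3n+1)\varepsilon.\tag{4.3}$$
Letting $\varepsilon\to0$ and $c\to\kappa$ gives $\sigma_{\rm ess}(A_k)\subset[\kappa^2/4,\infty)$. For $\kappa=0$ this inclusion is trivial.

### 4.2 The whole half-line is essential spectrum

Let $\kappa<\infty$ and $\xi\in\mathbb R$. Put
$$\zeta=\kappa/2+i\xi,\qquad\lambda=\zeta(\kappa-\zeta)=\kappa^2/4+\xi^2 .$$
We use radial test functions and a weak form of Weyl's criterion, in the spirit of [CL]. Fix $0<\varepsilon<1/2$ with $\kappa+\varepsilon\le1/\varepsilon$, and take $X$ from Proposition 5. Set
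$$a_j=\int_{\{j\le\varepsilon r<j+1\}}e^{\kappa r}d\mu .$$

We claim that $\log a_j=o(j)$. The upper bound follows from $\Phi\ge(\kappa-o(1))r$. For the lower bound, the definable function $t^{-1}\min_{|x|=t}\Phi$ has a limit, which must be $\kappa$. Apply (2.1) at a minimum point on the sphere $\varepsilon r=j+\frac12$.

Consequently there are infinitely many $j$ with
$$a_{j-1}+a_{j+1}\le3a_j.\tag{4.4}$$
Indeed, suppose (4.4) fails for all large $j$. If $a_j\ge a_{j-1}$ for one such $j$, then $a_{i+1}>2a_i$ for all $i\ge j$. Otherwise the sequence eventually decreases, and then $a_{j-1}>2a_j$ for all large $j$. Both alternatives contradict $\log a_j=o(j)$.

Choose $\chi\in C_c^\infty((-1,2))$ with $0\le\chi\le1$, $\chi=1$ on $[0,1]$ and $|\chi'|\le2$. For a large $j$ satisfying (4.4), put
$$f=\chi(\varepsilon r-j)\,e^{\zeta r}.$$
Then $\|f\|^2\ge a_j$. Write $u\approx u'$ if $\|u-u'\|\le C\varepsilon\|f\|$, with $C$ depending only on $n,\kappa,\xi$. By (4.4),
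$$\|\nabla f-\zeta f\,x/r\|^2\le4\varepsilon^2(a_{j-1}+a_{j+1})\le12\varepsilon^2\|f\|^2 .$$
Together with (3.1), this gives
$$df\approx\zeta fX,\qquad Xf\approx\zeta f,\qquad(\operatorname{div}X)f\approx0 .$$

We also have $(X\Phi)f\approx\kappa f$ for large $j$. To see this, note that $s\ge\kappa-\varepsilon$ on $\operatorname{supp}f$. Where $s\le\kappa+\varepsilon$, (3.2) and (3.3) give $|X\Phi-\kappa|\le(\kappa+2)\varepsilon$. Where $s>\kappa+\varepsilon$, we have $|f|^2e^{-\Phi}\le e^{-\varepsilon r}$ and $|X\Phi|\le e^{o(r)}$. That region therefore contributes at most $e^{-j+o(j)}\le\varepsilon^2a_j$ to $\|(X\Phi-\kappa)f\|^2$.

It follows that
$$d^*(fX)=(X\Phi-\operatorname{div}X)f-Xf\approx(\kappa-\zeta)f .$$
Hence, for every $g\in H^1(\mu)$,
$$|\langle df,dg\rangle-\lambda\langle f,g\rangle|\le C\varepsilon\|f\|\,(\|g\|^2+\|dg\|^2)^{1/2}.$$
Take $g=(A_0+1)^{-1}h$ with $h\in H_0$ arbitrary. Since $\|g\|^2+\|dg\|^2\le\|h\|^2$, we get
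$$\|f-(1+\lambda)(A_0+1)^{-1}f\|\le C\varepsilon\|f\| .$$
Let $\varepsilon\to0$ along a sequence, choosing the functions $f$ with disjoint supports. Weyl's criterion for $(A_0+1)^{-1}$ gives $\lambda\in\sigma_{\rm ess}(A_0)$.

Finally, the closure of the exact 1-forms reduces $A_1$, and $A_1=dd^*$ there. By the polar decomposition of $d$, this part of $A_1$ is unitarily equivalent to $A_0$ on $(\ker A_0)^\perp$. Since $\dim\ker A_0\le1$, we get $\sigma_{\rm ess}(A_0)\subset\sigma_{\rm ess}(A_1)$. Theorem 1 follows. ∎

## 5. Proof of Theorem 2

**Lemma 7.** *If $\Phi$ is admissible and $\kappa>0$, then $\ker A_k=0$ for $1\le k\le n$.*

*Proof.* We use a flow homotopy, a standard device in $L^2$ cohomology. By (3.1) and (4.3), there are a bounded smooth field $X$ and constants $R,c>0$ such that $X\cdot x>0$ and $G_X\ge c$ for $r\ge R$. Its flow $\varphi_t$ is complete and maps $U=\{r>R\}$ into itself for $t\ge0$.

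Let $S_t=\varphi_{-t}^*$. If $u$ is a smooth form with compact support in $U$, then so is $S_tu$ for $t\ge0$. By (4.1),
$$\frac d{dt}\|S_tu\|^2=-2\operatorname{Re}\langle L_XS_tu,S_tu\rangle\le-c\|S_tu\|^2 .$$
By density, in each degree $S_t$ is a strongly continuous semigroup on the $L^2(\mu)$ forms vanishing outside $U$, with $\|S_t\|\le e^{-ct/2}$.

Let $h\in\ker A_k$. Then $dh=0$ and $h$ is orthogonal to the range of $d$. By the $L^2$ Poincaré lemma on a ball [IL], $h=d\alpha$ on $\{r<R+2\}$ for some square-integrable $\alpha$. Choose a smooth $\chi$, compactly supported in that ball and equal to $1$ for $r\le R+1$. Then $u=h-d(\chi\alpha)\in H_k$ is closed and vanishes outside $U$.

Cartan's homotopy formula extends to distributions by continuity, and gives
$$u-S_\tau u=d\int_0^\tau S_t\,\iota_Xu\,dt .$$
The integral belongs to $H_{k-1}$ and the left side belongs to $H_k$. So the integral lies in the maximal domain of $d$. Therefore
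$$\|h\|^2=\langle u,h\rangle=\langle S_\tau u,h\rangle\to0\qquad(\tau\to\infty).\qquad∎$$

We now prove Theorem 2. By (2.2), $\kappa\ge0$, so Theorem 1 applies.

The equivalence (1)⇔(2) is Johnsen's theorem quoted in §1.2. Since $\ker A_0$ consists of the constants, (2) means $0\notin\sigma_{\rm ess}(A_0)$. By Theorem 1, this is (6).

Under (6), Theorem 1 and Lemma 7 show that $0\notin\sigma(A_k)$ for $k\ge1$, which is (4). Clearly (4)⇒(3), and (3)⇒(6) by Theorem 1. Finally, (6)⇒(5) is immediate, and (5)⇒(6) is (2.2). ∎

**Remark.** The method also applies to Johnsen's class of potentials, which need not be definable. It shows that his extra hypothesis $x\cdot\nabla\Phi\ge cr^{1+\omega}$ can be deleted.

Under his other hypotheses, the field $X=\nabla\Phi/|\nabla\Phi|$ has bounded derivative near infinity, so $G_X\to\infty$. By Lemma 6, every $A_k$ has compact resolvent. A real $h\in\ker A_1$ equals $df$ for some $f\in H^1_{\rm loc}$. Since $\mu$ is finite, the truncations $f_N=\max(-N,\min(f,N))$ lie in $H^1(\mu)$. Thus $0=\langle h,df_N\rangle\to\|h\|^2$, and $A_1$ is strictly positive.

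## 6. Proof of Theorem 3

We may assume that $f$ is real. For a $C^1$ field $Y$ and $f\in C_c^\infty$, (4.2) reads
$$\int(Y\Phi-\operatorname{div}Y)f^2d\mu=2\int f\,(Yf)\,d\mu.\tag{6.1}$$

**(a)** Take $X$ from Proposition 5, and a $C^1$ field $Y$ equal to $X/s$ near infinity. There,
$$Y\Phi-\operatorname{div}Y=\Big(1+\frac1\Phi\Big)\frac{X\Phi}s-\frac{\operatorname{div}X}s-\frac{Xr}\Phi .$$
Since $\kappa>0$, for small $\varepsilon$ this is at least $1/2$ outside some ball $B$. By (6.1) and Young's inequality,
$$\|f\|^2\le C\int_Bf^2d\mu+16\int|Y|^2|\nabla f|^2d\mu .$$
The field $Y$ is bounded, so this extends to $H^1(\mu)$. Apply it to $f$ minus its mean on $B$, and use the Poincaré inequality on $B$. Since $|Y|^2\le C(1+r^2)/(1+\Phi^2)$, part (a) follows.

**(b)** By Herbst's argument [BGL, §5.4], the logarithmic Sobolev inequality implies $\int e^{cr^2}d\mu<\infty$ for some $c>0$. Necessity then follows from (2.2).

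Conversely, suppose $\liminf\Phi/r^2>0$. Take $\varepsilon=1/4$, and $Y=rX$ near infinity. By (3.1) and (3.2), on all of $\mathbb R^n$,
$$Y\Phi-\operatorname{div}Y\ge\tfrac12|\Phi|-C,\qquad r+|Y|^2\le C(1+|\Phi|).$$
Let $f\in C_c^\infty$ with $\|f\|=1$, and put $E=1+\|\nabla f\|^2$. Then (6.1) and Young's inequality give
$$\int(r+|\Phi|)f^2d\mu\le CE.\tag{6.2}$$

We finish with a variant of Rosen's argument [R]. Put $g=fe^{-\Phi/2}$ and $h=ge^{-r}$. Since $|\nabla\Phi|\le Ce^r$, we have $\|h\|^2_{H^1(dx)}\le CE$. Choose $p>0$ with $H^1(\mathbb R^n)\subset L^{2+p}(\mathbb R^n)$. Jensen's inequality for the probability measure $g^2dx$ gives
$$\frac p2\int g^2\log g^2\,dx-(2+p)\int rg^2dx\le\log\int|h|^{2+p}dx\le CE .$$
Together with (6.2), this yields
$$\operatorname{Ent}_\mu(f^2)=\int g^2\log g^2\,dx+\int\Phi f^2d\mu\le C(1+\|\nabla f\|^2).$$
This is a defective logarithmic Sobolev inequality. The Poincaré inequality holds by Theorem 2. By Rothaus' lemma [BGL, §5.1], the two together imply the logarithmic Sobolev inequality. ∎

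## 7. Proof of Theorem 4

Write $K=T+N$, where
$$T=v\cdot\nabla_x-\nabla\Phi\cdot\nabla_v,\qquad N=-\Delta_v+\tfrac14|v|^2-\tfrac n2 .$$
Norms of functions of $(x,v)$ are taken in $L^2(dx\,dv)$.

### 7.1 Part (a)

By [HN, Theorem 1.1] and Theorem 1, it suffices to show that $\kappa=\infty$ implies that $K$ has compact resolvent. Let $u\in C_c^\infty(\mathbb R^{2n})$ satisfy $\|Ku\|+\|u\|\le1$. Since $T$ is skew-symmetric, computing $\operatorname{Re}\langle Ku,u\rangle$ gives
$$\|\nabla_vu\|+\big\||v|u\big\|\le C.\tag{7.1}$$

Take $X$ from Proposition 5 with $\varepsilon=1/2$. Then $X$ and $DX$ are bounded and $X\Phi\to\infty$. Choose $C_0$ with $X\Phi+C_0\ge0$ everywhere. We use
$$m(x,v)=\arctan(v\cdot X(x)),$$
a bounded version of the usual hypocoercive multipliers (compare [L2]). Both $m$ and $\nabla_vm$ are bounded, so (7.1) gives $|\langle Nu,mu\rangle|\le C$. Hence
$$\int\frac{X\Phi-v\cdot(DX)v}{1+(v\cdot X)^2}|u|^2=-\int(Tm)|u|^2=2\operatorname{Re}\langle Ku-Nu,mu\rangle\le C .$$
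Using (7.1) again,
$$\int\left(\frac{X\Phi+C_0}{1+(v\cdot X)^2}+|v|^2\right)|u|^2\le C.\tag{7.2}$$
The weight in (7.2) is nonnegative and tends to infinity as $|(x,v)|\to\infty$.

For $\chi\in C_c^\infty(\mathbb R^{2n})$, (7.1) also bounds $\|K(\chi u)\|$. Since $[\partial_{v_j},T]=\partial_{x_j}$, Hörmander's local subelliptic estimate [Hö] gives
$$\|\chi u\|_{H^\delta}\le C_\chi\big(\|K(\chi u)\|+\|\chi u\|\big)\le C'_\chi$$
for some $\delta>0$. By Rellich's theorem and (7.2), the functions $u$ under consideration form a relatively compact subset of $L^2$. Since $C_c^\infty$ is a core for $K$, the resolvent is compact.

### 7.2 Part (b)

In each example we show that $A_0$ has compact resolvent. We then construct nonzero $u_j\in C_c^\infty$ with disjoint supports and $\|Ku_j\|\le C\|u_j\|$, which rules out a compact resolvent for $K$. Fix $\beta\in C_c^\infty((-\frac18,\frac18))$ equal to $1$ near $0$.

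**First example.** Here $\Phi=W(x_1x_2)$ with $W(t)=t^2-t^4$. Since $W'^2/4-W''/2\to\infty$, the one-dimensional operator $A_0$ for $W$ has discrete spectrum. Its kernel is zero, because $e^{-W}$ is not integrable. So there is $c>0$ with
$$\int|g'|^2e^{-W}dt\ge c\int|g|^2e^{-W}dt,\qquad g\in C_c^\infty(\mathbb R).$$
Rescale this in $x_1$ for fixed $x_2$, then in $x_2$ for fixed $x_1$, and add. The result is
$$\int|\nabla f|^2d\mu\ge c\int(x_1^2+x_2^2)|f|^2d\mu .$$
By Rellich's theorem, $A_0$ has compact resolvent.

For $j\ge1$, put
$$u_j=\beta(x_2-j)\,\beta(v_2)\,\beta\big(\tfrac12v_1^2+\Phi(x)\big)\,\mathbf 1_{\{|x_1x_2|<1/\sqrt2\}} .$$
This function is smooth, since $W(\pm1/\sqrt2)=1/4$. On its support, $\Phi\ge0$, $|x_1|\le1/j$ and $|v|\le1$, and $\partial_2\Phi=x_1W'(x_1x_2)$ is bounded uniformly in $j$. We have
$$Tx_2=v_2,\qquad Tv_2=-\partial_2\Phi,\qquad T\big(\tfrac12v_1^2+\Phi\big)=v_2\,\partial_2\Phi .$$
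So $Tu_j$ is uniformly bounded, and clearly so is $Nu_j$. The support of $u_j$ has measure at most $C/j$, and $u_j=1$ on a set of measure at least $c/j$. Hence $\|Ku_j\|\le C\|u_j\|$.

**Second example.** Here $\Phi=x^2-\cos(x^3)$. The norms of $H^1(\mu)$ and $L^2(\mu)$ are equivalent to the Gaussian ones, so $A_0$ has compact resolvent.

Let $x_j=(2\pi j)^{1/3}$ and $I_j=\{x:|x^3-2\pi j|<\pi\}$. Uniformly on $I_j$,
$$\Phi(x)-\Phi(x_j)=1-\cos(x^3)+o(1).$$
So for large $j$ the function
$$u_j=\beta\big(\tfrac12v^2+\Phi(x)-\Phi(x_j)\big)\mathbf 1_{I_j}(x)$$
is smooth and supported in $I_j\times[-1,1]$. It equals $1$ on a set of measure at least $c|I_j|$. Since $Tu_j=0$ and $Nu_j$ is uniformly bounded, $\|Ku_j\|\le C\|u_j\|$. ∎

## 8. Sharpness and scope

Neither hypothesis can be dropped from Theorems 1 and 2. Normalising constants are omitted below.

**(A1) is needed.** The potential $\Phi=x^2(2+\sin x)$ satisfies (A2) and has $\kappa=\infty$. Put $b_j=\pi/2+2\pi j$, and let $f_j$ increase linearly from $0$ to $1$ on $[b_j-1,b_j+1]$ and be constant on either side. Then $\|f_j'\|^2\le e^{-2(b_j-1)^2}$. The well near $b_j+\pi$ gives $\operatorname{Var}_\mu f_j\ge e^{-(1+o(1))b_j^2}$. So the Poincaré inequality fails.

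**In (A2), $o(|x|)$ cannot be replaced by a small multiple of $|x|$.** Let $\Phi=x^2e^{2a\langle y\rangle}$, where $\langle y\rangle=\sqrt{1+y^2}$ and $a>0$. This potential is definable, satisfies $\|\Phi''\|\le e^{(2a+o(1))r}$, and has $\kappa=0$.

With $u=xe^{a\langle y\rangle}$, the measure becomes $e^{-u^2}du\otimes e^{-a\langle y\rangle}dy$, and each factor satisfies a Poincaré inequality. Write $F(u,y)=f(x,y)$ and compare $F$ with its average over $|u|\le1$ for fixed $y$. This gives
$$\operatorname{Var}_\mu f\le C\int\big(|F_u|^2+\mathbf 1_{\{|u|\le1\}}|F_y|^2\big)d\mu\le C'\int|\nabla f|^2d\mu .$$
So the Poincaré inequality holds although $\kappa=0$.

The proofs do not give explicit Poincaré or logarithmic Sobolev constants, and we do not extend the description of the operator domains in [J, Theorem 1.7]. Polynomials with $\kappa<0$, which never define finite measures, are not classified here.
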